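\documentclass[11pt,a4paper,reqno]{amsproc}
\usepackage[british]{babel}
\usepackage{a4wide,amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=blue,linkcolor=red,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ph}{\mathrm{Prob}_{1/2}}
\DeclareMathOperator{\lin}{span}

\begin{document}

\title[Random walks on modules]{Random walks on modules and\\ Poisson boundaries of group extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in any infinite-dimensional finitely generated module over a finitely generated group, the span of a suitable random walk has linearly growing dimension. The step distribution can be taken symmetric, of finite entropy, and with finite moments of all orders below $1/2$. This extends a theorem of Erschler from Schreier graphs to linear representations over arbitrary fields. We deduce that every finitely generated amenable group carries such a measure for which all soluble normal subgroups act faithfully on the Poisson boundary, up to the FC-hypercentre. In particular, the power moment version of the Kaimanovich--Vershik conjecture holds for soluble extensions of groups of subexponential growth. For arbitrary groups it remains open.
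\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A countable group is amenable precisely if some fully supported probability measure on it has trivial \emph{Poisson boundary}. This was conjectured by Furstenberg~\cite{furstenberg} and proved by Kaimanovich--Vershik~\cite{KV} and Rosenblatt~\cite{rosenblatt}. In the opposite direction, Kaimanovich and Vershik conjectured that every group of exponential growth carries a symmetric measure with non-trivial boundary. Such a measure cannot always be finitely supported~\cite{BE17}. The conjecture was confirmed by Frisch, Hartman, Tamuz and Vahidi Ferdowsi~\cite{FHTV}, who found a measure of finite entropy with non-trivial boundary on every finitely generated group that is not virtually nilpotent. Erschler and Kaimanovich~\cite{EK} then showed that the kernel of the boundary action can be made equal to the \emph{FC-hypercentre}, which is the smallest it can be~\cite{LZ,jaworski}.

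These constructions come without any moment estimate. Moments, however, are what ties the boundary to the geometry of the group: a measure of finite entropy with non-trivial boundary and a finite power moment forces at least stretched exponential growth. This is the method of Erschler~\cite{erschler04} and Erschler--Zheng~\cite{EZ}, and it leads to the power moment version of the conjecture: \emph{does every group of exponential growth carry a symmetric measure with finite entropy, a finite moment of some positive order, and non-trivial Poisson boundary?} The closest general result is a theorem of Erschler~\cite{erschler05}, by which every infinite Schreier graph is transient for a symmetric measure with a finite moment of any prescribed order below $1/2$. It answers the question for permutational wreath products. For other extensions, a count of visited points has to be replaced by the dimension of a span in a module (compare~\cite{EF}), and linear relations between the visited vectors put this dimension out of reach of the usual potential theory.

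Our main result is the linear counterpart of Erschler's theorem (Theorem~\ref{theorem:span}). It holds for all finitely generated groups, all fields and all infinite-dimensional finitely generated modules, with the same exponent $1/2$. In the proof, hitting probabilities are replaced by Harder--Narasimhan filtrations of random subspaces, and the measure is a convex combination over all scales, in the spirit of~\cite{KV}. As a consequence, the theorem of Erschler and Kaimanovich holds with power moments on the soluble normal subgroups of any finitely generated amenable group (Theorem~\ref{theorem:boundary}). This gives an affirmative answer to the question above whenever the exponential growth rate drops modulo a soluble normal subgroup (Corollary~\ref{corollary:growth}). We do not settle the question for arbitrary groups.

Section~\ref{section:entropy} contains an entropy criterion for an element to act non-trivially on the boundary. Barycentres of random subspaces are constructed in Section~\ref{section:filtrations} and used in Section~\ref{section:modules} to prove the main result. Section~\ref{section:boundary} treats Poisson boundaries, and Section~\ref{section:liouville} collects the consequences for the Liouville property.

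\section{Entropy and separating measures}\label{section:entropy}

Throughout, $G$ is a group with a finite symmetric generating set $S$ containing the neutral element $e$, and $\vert g \vert$ denotes word length. The \emph{$\mu$-random walk} of a probability measure $\mu$ on $G$ is the sequence of products $g_{1}\cdots g_{n}$ of independent $\mu$-distributed elements. We write $H$ for Shannon entropy, and $\Ph(G)$ for the set of probability measures $\mu$ on $G$ with
\[
H(\mu) < \infty \qquad \text{and} \qquad \sum\nolimits_{g \in G} \vert g \vert^{\alpha}\mu(g) < \infty \quad \text{for all } \alpha \in \left(0,\tfrac{1}{2}\right).
\]
A measure $\mu$ \emph{dominates} a measure $\kappa$ if $\mu \geq c\kappa$ for some $c>0$.

\begin{lem}\label{lemma:mixture} For every countable subset of $\Ph(G)$, some symmetric, fully supported element of $\Ph(G)$ dominates all its members. \end{lem}

\begin{proof} Add the Dirac measures to the set and list it as $(\kappa_{j})_{j \geq 1}$. Choose positive $\alpha_{j} < \frac12$ increasing to $\frac12$, and put
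\[
w_{j} \, \defeq \, 2^{-j}\Bigl(1 + H(\kappa_{j}) + \sum\nolimits_{g} \vert g \vert^{\alpha_{j}}\kappa_{j}(g)\Bigr)^{-1}.
\]
The normalization of $\sum_{j} w_{j}\kappa_{j}$ has the required moments. Its entropy is finite, since $\sum_{j} w_{j}H(\kappa_{j})$ and $\sum_{j} w_{j}\log(1/w_{j})$ converge. Now average it with its image under inversion. \end{proof}

Let $\mu$ be fully supported. A function $f$ on $G$ is \emph{$\mu$-harmonic} if $f(x) = \sum_{g} f(xg)\mu(g)$ for all $x \in G$. The kernel of the action of $G$ on the Poisson boundary is the normal subgroup
\[
K_{\mu} \, \defeq \, \{ g \in G \mid f(gx) = f(x) \text{ for all } x \in G \text{ and all bounded $\mu$-harmonic } f \},
\]
and the boundary is trivial if and only if $K_{\mu} = G$. If $H(\mu) < \infty$, then the asymptotic entropy $h(\mu) \defeq \lim_{n} H(\mu^{\ast n})/n$ equals the Furstenberg entropy of the Poisson boundary~\cite{derriennic,KV}. Since $\mu$ and its image $\bar{\mu}$ on $G/K_{\mu}$ have the same bounded harmonic functions, it follows that
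\begin{equation}\label{equation:entropy}
h(\mu) \, = \, h(\bar{\mu}).
\end{equation}

For $a \in G$ and a sequence $y = (y_{j})_{j \geq 1}$ in $G$, let
\[
\Phi_{m}(a,y) \, \defeq \, H\bigl( (y_{1}a^{\epsilon_{1}}y_{1}^{-1}) \cdots (y_{m}a^{\epsilon_{m}}y_{m}^{-1}) \bigr),
\]
where $\epsilon_{1},\epsilon_{2},\ldots$ are independent and uniform in $\{0,1\}$. This quantity is non-decreasing in $m$ and at most $m\log 2$.

\begin{definition} A probability measure $\kappa$ on $G$ is \emph{separating} for $a \in G$ if, for every probability measure $\beta$ dominating $\kappa$, the $\beta$-random walk $Y = (Y_{j})_{j \geq 1}$ satisfies
\[
\liminf\nolimits_{m \to \infty} \tfrac{1}{m}\E \Phi_{m}(a,Y) \, > \, 0 .
\]
\end{definition}

The next argument goes back to the study of lamplighter groups in~\cite{KV}; see also~\cite{EF}.

\begin{prop}\label{proposition:criterion} Let $\mu$ be a fully supported probability measure of finite entropy on $G$. If $\mu$ dominates a separating measure for $a \in G$, then $a \notin K_{\mu}$. \end{prop}

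\begin{proof} Note that $a \neq e$. Choose $p \in (0,1)$ with $p(\delta_{e}+\delta_{a}) \leq \mu$ and write $\mu = \frac{p}{2}(\delta_{e}+\delta_{a}) + (1-p)\nu$, so that $(1-p)\nu \geq \frac12\mu$. We realize each step of the $\mu$-random walk $(Z_{n})$ as a \emph{switch} $a^{\epsilon}$ with probability $p$, and as a $\nu$-distributed \emph{move} otherwise. Let $Y_{j}$ be the product of the moves preceding the $j$-th switch. Then $Y$ is the random walk of the measure
\[
\beta \, \defeq \, p\sum\nolimits_{i \geq 0}(1-p)^{i}\nu^{\ast i} \, \geq \, \tfrac{p}{2}\mu .
\]
If $m(n)$ is the number of switches and $X_{n}$ the product of the moves up to time $n$, then
\[
Z_{n} \, = \, (Y_{1}a^{\epsilon_{1}}Y_{1}^{-1}) \cdots (Y_{m(n)}a^{\epsilon_{m(n)}}Y_{m(n)}^{-1})\, X_{n}.
\]
Suppose that $a \in K_{\mu}$. Then $Z_{n}K_{\mu} = X_{n}K_{\mu}$ is measurable with respect to the $\sigma$-algebra $\mathscr{F}$ generated by the moves and the switching times. With $m \defeq \lfloor pn/2 \rfloor$, we obtain
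\[
H(Z_{n}) - H(Z_{n}K_{\mu}) \, \geq \, H(Z_{n} \mid \mathscr{F}) \, = \, \E\Phi_{m(n)}(a,Y) \, \geq \, \E\Phi_{m}(a,Y) - \mathbb{P}(m(n)<m)\, m \log 2 .
\]
The last probability tends to $0$. Hence $h(\mu) > h(\bar{\mu})$, which contradicts~\eqref{equation:entropy}. \end{proof}

\section{Filtrations and barycentres}\label{section:filtrations}

In this section and the next, $\K$ is a field, $M$ is a $\K G$-module, and $\mathscr{L}(M)$ is the set of finite-dimensional linear subspaces of $M$. We need an equivariant way of averaging elements of $\mathscr{L}(M)$. For permutation modules, Bartholdi~\cite{bartholdi} obtains one from Steiner points. In the absence of an invariant basis we use the construction of Harder and Narasimhan~\cite{HN}. The underlying geometry is that of a non-positively curved cone (see~\cite{cornut}), and Lemma~\ref{lemma:variance}(1) is a form of the variance inequality for barycentres in such spaces~\cite{sturm}. We give direct proofs of what is needed.

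A \emph{filtration} is a family $F = (F_{t})_{t \in (0,1]}$ of the form $F_{t} = \lin\{ x_{i} \mid f_{i} \geq t \}$, where $x_{1},\ldots,x_{n} \in M$ are linearly independent and carry \emph{weights} $f_{1},\ldots,f_{n} \in [0,1]$. Each $U \in \mathscr{L}(M)$ is regarded as a constant filtration. For filtrations $F,F'$, let
\[
\vert F \vert \defeq \int_{0}^{1} \dim F_{t} \, dt, \qquad \langle F,F' \rangle \defeq \int_{0}^{1}\!\!\int_{0}^{1} \dim (F_{s} \cap F'_{t}) \, ds\, dt, \qquad \Vert F \Vert^{2} \defeq \langle F,F \rangle ,
\]
and $D(F,F') \defeq \Vert F \Vert^{2} + \Vert F' \Vert^{2} - 2\langle F,F' \rangle$. These quantities are invariant under $G$. Any two flags in a finite-dimensional vector space are split by a common basis. So $F$ and $F'$ can be described by the same vectors $x_{i}$, with weights $f_{i}$ and $f'_{i}$, and then
\[
\vert F \vert = \sum\nolimits_{i} f_{i}, \qquad \langle F,F' \rangle = \sum\nolimits_{i} f_{i}f'_{i}, \qquad D(F,F') = \sum\nolimits_{i} (f_{i}-f'_{i})^{2} \geq 0 .
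\]

\begin{lem}\label{lemma:lipschitz} Let $F,F'$ be filtrations and let $\theta \in (0,1]$. The following hold.
\begin{enumerate}
\item[$(1)$] For every $U \in \mathscr{L}(M)$, we have $\langle U,F \rangle \leq \langle U,F' \rangle + \theta \dim U + \frac{1}{4\theta}D(F,F')$.
\item[$(2)$] The set $\{ t \in [\theta,1] \mid F_{t} \not\subseteq F'_{t} \}$ has Lebesgue measure at most $\sqrt{\vert F \vert D(F,F')/\theta}$.
\end{enumerate} \end{lem}

\begin{proof} We work in a common basis.

(1) For $t > \theta$, the space $F_{t}$ lies in the sum of $F'_{t-\theta}$ and the span of those $x_{i}$ with $f'_{i}+\theta < t \leq f_{i}$. Hence,
\[
\dim (U \cap F_{t}) \, \leq \, \dim (U \cap F'_{t-\theta}) + \#\{ i \mid f'_{i}+\theta < t \leq f_{i} \} .
\]
Integrate over $t \in (\theta,1]$, use the bound $\dim U$ for $t \leq \theta$, and note that $\max\{u-\theta,0\} \leq u^{2}/(4\theta)$ for all real $u$.

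(2) The set is covered by the intervals $(f'_{i},f_{i}]$ with $f_{i} \geq \theta$. There are at most $\vert F \vert/\theta$ of them, so the Cauchy--Schwarz inequality gives the bound. \end{proof}

By a \emph{random subspace} we mean, in this section, an $\mathscr{L}(M)$-valued random variable taking only finitely many values.

\begin{prop}\label{proposition:barycentre} For every random subspace $V$, there is a filtration $F$, depending only on the law of $V$, such that $\vert F \vert = \E \dim V$, $\E\langle V,F \rangle = \Vert F \Vert^{2}$, and
\[
\E \langle V,F' \rangle \, \leq \, \langle F,F' \rangle \qquad \text{for every filtration } F' .
\]
\end{prop}

We call $F$ the \emph{barycentre} of $V$.

\begin{proof} Let $E$ be the sum of the values of $V$, and put $r(W) \defeq \E \dim (V \cap W)$ for $W \in \mathscr{L}(M)$. The function $r$ takes finitely many values. Since $(V \cap W) + (V \cap W') \subseteq V \cap (W+W')$,
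\begin{equation}\label{equation:supermodular}
r(W+W') + r(W \cap W') \, \geq \, r(W) + r(W') .
\end{equation}
We define $0 = E_{0} \subsetneq \ldots \subsetneq E_{n} = E$ recursively. Let $\lambda_{i} \in [0,1]$ be the maximum of
\[
\frac{r(W)-r(E_{i-1})}{\dim (W/E_{i-1})} \qquad (E_{i-1} \subsetneq W \subseteq E),
\]
and let $E_{i}$ be a maximizer of largest dimension. This choice forces $\lambda_{1} > \ldots > \lambda_{n}$. Pick a basis adapted to the flag, and let $F$ give weight $\lambda_{i}$ to the basis vectors in $E_{i}\setminus E_{i-1}$.

For $W \in \mathscr{L}(M)$ and $W_{i} \defeq W \cap E_{i}$, inequality~\eqref{equation:supermodular} yields
\[
r(W_{i}) - r(W_{i-1}) \, \leq \, r(W_{i}+E_{i-1}) - r(E_{i-1}) \, \leq \, \lambda_{i}\dim (W_{i}/W_{i-1}) .
\]
Summing over $i$, we find that $r(W) = r(W_{n}) \leq \langle W,F \rangle$, with equality if $W$ is one of the $E_{j}$. The case $W = E$ gives $\vert F \vert = \E\dim V$. The other two assertions follow by taking $W = F_{t}$ and $W = F'_{t}$, respectively, and integrating over $t$. \end{proof}

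\begin{lem}\label{lemma:variance} Let $V$ be a random subspace with barycentre $F$. The following hold.
\begin{enumerate}
\item[$(1)$] Let $g \in G$ be independent of $V$, with finitely supported law $\beta$, and let $F'$ be the barycentre of $gV$. Then
\[
\sum\nolimits_{x \in G} \beta(x) D(xF,F') \, \leq \, \Vert F \Vert^{2} - \Vert F' \Vert^{2} .
\]
\item[$(2)$] Let $V' \supseteq V$ be a random subspace with barycentre $F'$. Then
\[
\Vert F' \Vert^{2} \, \leq \, \Vert F \Vert^{2} + 2\,\E \dim (V'/V) .
\]
\end{enumerate} \end{lem}

\begin{proof} (1) By Proposition~\ref{proposition:barycentre},
\[
\Vert F' \Vert^{2} \, = \, \sum\nolimits_{x} \beta(x)\, \E\langle V,x^{-1}F' \rangle \, \leq \, \sum\nolimits_{x} \beta(x) \langle xF,F' \rangle .
\]
Substitute this into the definition of $D$.

(2) With $h \defeq \E\dim(V'/V)$, we have
\[
\Vert F' \Vert^{2} = \E\langle V',F' \rangle \leq \E\langle V,F' \rangle + h \leq \langle F,F' \rangle + h \leq \tfrac12 \Vert F \Vert^{2} + \tfrac12 \Vert F' \Vert^{2} + h . \qedhere
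\]
\end{proof}

\section{Random walks on modules}\label{section:modules}

If all orbits of a permutation group are infinite, then every finite set can be moved off itself~\cite{neumann}. We begin with a quantitative linear version of this fact.

\begin{prop}\label{proposition:displacement} Suppose that $M$ has no non-zero finite-dimensional submodule, and let $C \defeq 8\vert S \vert(\vert S \vert+1)^{2}$. For every $U \in \mathscr{L}(M)$ of dimension $m \geq 1$ and every $\epsilon \in (0,1]$, there is $g \in G$ with
\[
\vert g \vert \, \leq \, Cm^{2}\epsilon^{-3} \qquad \text{and} \qquad \dim (U \cap gU) \, \leq \, \epsilon m .
\]
\end{prop}

\begin{proof} Let $s_{1},s_{2},\ldots$ be independent and uniform in $S$, and let $F^{(n)}$ be the barycentre of $s_{n}\cdots s_{1}U$. Then $\vert F^{(n)} \vert = m$ for all $n$, and $\Vert F^{(0)} \Vert^{2} = m$. By Lemma~\ref{lemma:variance}(1) and the pigeonhole principle, there is $n \leq Cm^{2}\epsilon^{-3}$ such that $F \defeq F^{(n)}$ and $F' \defeq F^{(n+1)}$ satisfy
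\[
\forall s \in S \colon \quad D(sF,F') \, < \, \frac{\vert S \vert \epsilon^{3}}{Cm} .
\]
This includes the case $s = e$.

Assume that $F_{\epsilon} \neq 0$. For each $t \in [\frac{\epsilon}{2},\epsilon]$, the space $F_{t}$ is then non-zero and finite-dimensional, hence not invariant. So $F'_{t} \not\subseteq F_{t}$, or $sF_{t} \not\subseteq F'_{t}$ for some $s \in S$. Applying Lemma~\ref{lemma:lipschitz}(2) with $\theta = \frac{\epsilon}{2}$ to these $\vert S \vert + 1$ conditions, we get
\[
\frac{\epsilon}{2} \, < \, (\vert S \vert+1)\sqrt{\frac{2m}{\epsilon}\cdot\frac{\vert S \vert \epsilon^{3}}{Cm}} \, = \, \frac{\epsilon}{2},
\]
which is absurd. Therefore $F_{\epsilon} = 0$, and $\E \dim (U \cap s_{n}\cdots s_{1}U) \leq \langle F,U \rangle \leq \epsilon m$. Some value of $s_{n}\cdots s_{1}$ is thus as required. \end{proof}

A standard argument will allow us to remove the hypothesis on submodules.

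\begin{lem}\label{lemma:quotient} If $M$ is finitely generated and infinite-dimensional, then $M$ has a non-zero quotient without non-zero finite-dimensional submodules. \end{lem}

\begin{proof} Let $U \in \mathscr{L}(M)$ generate $M$. We first check that any submodule $M'$ of finite codimension is finitely generated. Write $M = W \oplus M'$ as vector spaces, put $E \defeq U + \sum_{s \in S} sW$, and let $M''$ be the submodule generated by $E \cap M'$. Since $E = W + (E \cap M')$, the space $W + M''$ is a submodule containing $U$. Hence $M'' = M'$.

Consequently, the union of a chain of submodules of infinite codimension has infinite codimension. By Zorn's lemma there is a maximal such submodule, and the corresponding quotient is as desired. \end{proof}

\begin{thm}\label{theorem:span} Let $U \in \mathscr{L}(M)$ generate an infinite-dimensional submodule of $M$. Then there is $\kappa \in \Ph(G)$ such that, for every probability measure $\beta$ on $G$ dominating $\kappa$, the $\beta$-random walk $(Y_{j})_{j \geq 1}$ satisfies
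\[
\inf\nolimits_{n \geq 1} \tfrac{1}{n}\, \E \dim (Y_{1}U + \ldots + Y_{n}U) \, > \, 0 .
\]
In particular, this holds for some symmetric, fully supported $\beta \in \Ph(G)$. \end{thm}

\begin{proof} The last assertion follows from the first by Lemma~\ref{lemma:mixture}. Passing to a quotient does not increase dimensions. By Lemma~\ref{lemma:quotient}, we may therefore assume that $M$ has no non-zero finite-dimensional submodule and that $r \defeq \dim U \geq 1$.

Put $\epsilon_{k} \defeq \frac{1}{8}(k+1)^{-2}$ for $k \geq 0$, so that $\sum_{k}\epsilon_{k} < \frac14$. Starting from $U_{0} \defeq U$, we use Proposition~\ref{proposition:displacement} to choose $g_{k} \in G$ and $U_{k+1} \defeq U_{k} + g_{k}U_{k}$ with
\[
\dim U_{k} \leq 2^{k}r, \qquad \vert g_{k} \vert \leq C4^{k}r^{2}\epsilon_{k}^{-3}, \qquad \dim (U_{k} \cap g_{k}U_{k}) \leq \epsilon_{k}2^{k}r .
\]
Let $\kappa$ be the normalization of $\delta_{e} + \sum_{k \geq 0} (k+1)^{4}2^{-k}\delta_{g_{k}^{-1}}$. The weights decay exponentially, so $H(\kappa) < \infty$. The bound on $\vert g_{k} \vert$ gives finite moments of all orders below $\frac12$. Thus $\kappa \in \Ph(G)$.

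Fix $c > 0$ and $n \geq 1$, and choose $K$ with $2^{K} \geq 8n$. We will prove that
\begin{equation}\label{equation:goal}
\E \dim (Y_{1}U + \ldots + Y_{n}U) \, \geq \, \tfrac{1}{56}\, crn
\end{equation}
for every probability measure $\beta$ satisfying
\begin{equation}\label{equation:weights}
\beta(e) \geq c, \qquad \beta(g_{k}^{-1}) \geq c(k+1)^{4}2^{-k} \quad (0 \leq k < K).
\end{equation}
This implies the theorem. Conditioning $\beta$ on a large finite set preserves~\eqref{equation:weights}, and the left-hand side of~\eqref{equation:goal} is continuous in $\beta$ for the total variation norm. We may thus assume that $\beta$ is finitely supported.

\textit{Claim 1.} If $F,F'$ are filtrations with $\langle U,F \rangle \geq r$ and $\vert F \vert \leq nr$, then
\[
\Delta \, \defeq \, \sum\nolimits_{x \in G} \beta(x) D(xF,F') \, \geq \, \tfrac{1}{28}\, cr .
\]

\textit{Proof of Claim 1.} Let $k < K$. For every $t \in (0,1]$,
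\[
\dim (U_{k+1} \cap F_{t}) \, \geq \, \dim (U_{k} \cap F_{t}) + \dim (g_{k}U_{k} \cap F_{t}) - \dim (U_{k} \cap g_{k}U_{k}),
\]
and therefore
\[
\langle U_{k+1},F \rangle \, \geq \, \langle U_{k},F \rangle + \langle U_{k},g_{k}^{-1}F \rangle - \epsilon_{k}2^{k}r .
\]
Two applications of Lemma~\ref{lemma:lipschitz}(1) with $\theta = \epsilon_{k}$ give
\[
\langle U_{k},F \rangle \, \leq \, \langle U_{k},g_{k}^{-1}F \rangle + 2\epsilon_{k}2^{k}r + 2(k+1)^{2}\bigl( D(F,F') + D(g_{k}^{-1}F,F') \bigr) .
\]
By~\eqref{equation:weights}, $D(F,F') \leq \Delta/c$ and $D(g_{k}^{-1}F,F') \leq 2^{k}(k+1)^{-4}\Delta/c$. Writing $b_{k} \defeq \langle U_{k},F \rangle/(2^{k}r)$, we conclude that
\[
b_{k+1} \, \geq \, b_{k} - \tfrac{3}{2}\epsilon_{k} - \frac{\Delta}{cr}\bigl( (k+1)^{2}2^{-k} + (k+1)^{-2} \bigr) .
\]
Now $b_{0} \geq 1$ and $b_{K} \leq \vert F \vert/(2^{K}r) \leq \frac18$, while $\sum_{k \geq 0} (k+1)^{2}2^{-k} = 12$ and $\sum_{k \geq 0} (k+1)^{-2} < 2$. Summation yields $\frac18 \geq 1 - \frac38 - 14\Delta/(cr)$, as claimed. \hfill $\square_{\text{Claim 1}}$

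Let $W_{j} \defeq Y_{1}U + \ldots + Y_{j}U$, with $W_{0} \defeq 0$. Denote the barycentres of $W_{j}$ and $U + W_{j}$ by $A^{(j)}$ and $F^{(j)}$, respectively, and put $\Delta_{j} \defeq \sum_{x} \beta(x)D(xF^{(j)},A^{(j+1)})$.

\textit{Claim 2.} We have $\Delta_{0} + \ldots + \Delta_{n-1} \leq 2\,\E\dim W_{n}$.

\textit{Proof of Claim 2.} Splitting off the first step shows that $W_{j+1}$ has the law of $g(U+W_{j})$, where $g$ is $\beta$-distributed and independent of $W_{j}$. In particular, $\E\dim (U+W_{j}) = \E\dim W_{j+1}$. The two parts of Lemma~\ref{lemma:variance} now give
\[
\Delta_{j} \, \leq \, \Vert F^{(j)} \Vert^{2} - \Vert A^{(j+1)} \Vert^{2} \, \leq \, \Vert A^{(j)} \Vert^{2} - \Vert A^{(j+1)} \Vert^{2} + 2(\E\dim W_{j+1} - \E\dim W_{j}) .
\]
Since $A^{(0)} = 0$, the claim follows by summing over $j < n$. \hfill $\square_{\text{Claim 2}}$

For $j < n$, Proposition~\ref{proposition:barycentre} shows that $\vert F^{(j)} \vert \leq nr$ and $\langle U,F^{(j)} \rangle \geq \E\langle U+W_{j},U \rangle = r$. So $\Delta_{j} \geq cr/28$ by Claim~1, and~\eqref{equation:goal} follows from Claim~2. \end{proof}

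For a permutation module and the line spanned by a point, the dimension in Theorem~\ref{theorem:span} is the number of distinct points among $Y_{1}x,\ldots,Y_{n}x$. Its linear growth implies transience, and we recover the theorem of Erschler~\cite{erschler05} quoted in the introduction.

\section{Poisson boundary and soluble normal subgroups}\label{section:boundary}

To pass from modules to boundaries, we attach subspaces to the elements of a normal subgroup. The extension need not split, and the normal subgroup need not be abelian.

\begin{definition} Let $N$ be a normal subgroup of $G$ and $M$ a $\K G$-module. A \emph{linear support} on $N$ is a map $\sigma \colon N \to \mathscr{L}(M)$ such that, for all $x,y \in N$ and $g \in G$,
\[
\sigma(e) = 0, \qquad \sigma(xy^{-1}) \subseteq \sigma(x) + \sigma(y), \qquad \sigma(gxg^{-1}) = g\sigma(x) .
\]
An element $a \in G$ is \emph{spread} if it belongs to a normal subgroup with a linear support $\sigma$ such that $\sigma(a)$ generates an infinite-dimensional submodule. \end{definition}

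\begin{prop}\label{proposition:spread} Every spread element of $G$ has a separating measure in $\Ph(G)$. \end{prop}

\begin{proof} Let $a$ be spread, as witnessed by $\sigma$. Apply Theorem~\ref{theorem:span} to $U \defeq \sigma(a)$ to obtain $\kappa \in \Ph(G)$. Consider any sequence $y$ in $G$, put $a_{j} \defeq y_{j}ay_{j}^{-1}$, and let
\[
J \, \defeq \, \{ j \leq m \mid y_{j}U \not\subseteq y_{j+1}U + \ldots + y_{m}U \} .
\]
Then $\vert J \vert \dim U \geq \dim (y_{1}U + \ldots + y_{m}U)$. For each subspace $W$, the elements $x$ with $\sigma(x) \subseteq W$ form a subgroup. Hence $a_{j} \notin \langle a_{j+1},\ldots,a_{m} \rangle$ for $j \in J$, so that $\epsilon_{j}$ is determined by $\epsilon_{1},\ldots,\epsilon_{j-1}$ and the product $a_{1}^{\epsilon_{1}}\cdots a_{m}^{\epsilon_{m}}$. By the chain rule for mutual information, $\Phi_{m}(a,y) \geq \vert J \vert \log 2$. Thus $\kappa$ is separating for $a$. \end{proof}

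Abelian normal subgroups of finite rank are not covered by this. For them, an absolute value takes the place of dimension.

\begin{lem}\label{lemma:finite.rank} Let $G$ be amenable and let $A$ be a torsion-free abelian normal subgroup of $G$. Suppose that $A \otimes \mathbb{Q}$ has a finite-dimensional irreducible submodule $V$ on which $G$ acts with infinite image. Then some element of $A$ has a separating measure in $\Ph(G)$. \end{lem}

\begin{proof} By the Tits alternative~\cite{tits}, the image of $G$ in $\mathrm{GL}(V)$ is virtually soluble. The unipotent radical of its Zariski closure fixes a non-zero submodule of $V$, hence is trivial. So the identity component of the closure is a torus. Its preimage $G_{0}$ is a finitely generated normal subgroup of finite index $q$ in $G$, which acts diagonalizably over a number field $L$.

Since $G_{0}$ has infinite image, there are a character $\chi \colon G_{0} \to L^{\times}$, an element $t \in G_{0}$ with $\chi(t)$ not a root of unity, and a non-zero $\mathbb{Q}$-linear map $p \colon V \to L$ with $p(hv) = \chi(h)p(v)$ for all $h \in G_{0}$ and $v \in V$. Kronecker's theorem provides an absolute value on $L$ with $\vert \chi(t) \vert \neq 1$. Fix $a \in A \cap V$ with $p(a) \neq 0$, and let $\kappa \in \Ph(G)$ be the normalization of $\sum_{j \geq 1} j^{-3/2}\delta_{t^{j}}$.

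Let $\beta$ dominate $\kappa$, let $Y$ be the $\beta$-random walk, and let $\rho_{1} < \rho_{2} < \ldots$ be the times at which $Y$ visits $G_{0}$. Their increments are independent and identically distributed, with mean at most $q$. The sequence $T_{i} \defeq \log \vert \chi(Y_{\rho_{i}}) \vert$ is a random walk on $\mathbb{R}$. The characteristic function $\psi$ of its steps satisfies
\[
1 - \operatorname{Re} \psi(\theta) \, \geq \, c\sum\nolimits_{j \geq 1} j^{-3/2}\bigl(1 - \cos (j\theta\log \vert \chi(t) \vert)\bigr) \, \geq \, c'\vert \theta \vert^{1/2}
\]
for small $\theta$, with constants $c,c' > 0$. Hence $1/(1-\operatorname{Re}\psi)$ is integrable near $0$, and the walk is transient by the Chung--Fuchs criterion~\cite{ChungFuchs}. That is, $C_{0} \defeq \sum_{i \geq 1}\mathbb{P}(\vert T_{i} \vert \leq \log 3)$ is finite.

Given $m \geq 2q$, let $\ell \defeq \lfloor m/(2q) \rfloor$. Join distinct $i,i' \in \{1,\ldots,\ell\}$ if $\vert T_{i}-T_{i'} \vert \leq \log 3$. This graph has at most $C_{0}\ell$ edges in expectation. By Tur\'an's theorem and Jensen's inequality, a largest independent set $J$ satisfies $\E\vert J \vert \geq \ell/(1+2C_{0})$. The numbers $\vert p(Y_{\rho_{i}}a) \vert$ with $i \in J$ differ from one another by factors greater than $3$, so the vectors $Y_{\rho_{i}}a$ with $i \in J$ have pairwise distinct subset sums. As $A$ is abelian, conditioning on the remaining exponents gives $\Phi_{m}(a,Y) \geq \vert J \vert \log 2$ whenever $\rho_{\ell} \leq m$. The probability of this event tends to $1$ as $m \to \infty$. Thus $\kappa$ is separating for $a$. \end{proof}

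\begin{cor}\label{corollary:abelian} Let $G$ be amenable, and suppose that every non-trivial conjugacy class of $G$ is infinite. Then every non-trivial abelian normal subgroup $A$ of $G$ contains an element with a separating measure in $\Ph(G)$. \end{cor}

\begin{proof} Suppose that $A$ contains an element $a$ of prime order $p$. Then $\{ x \in A \mid x^{p} = e \}$ is an $\mathbb{F}_{p}G$-module with the linear support $x \mapsto \mathbb{F}_{p}x$. Since the orbit of $a$ is infinite, $a$ is spread, and Proposition~\ref{proposition:spread} applies.

If $A$ is torsion-free, then $x \mapsto \mathbb{Q}x \subseteq A \otimes \mathbb{Q}$ is a linear support on $A$. Either some element of $A$ is spread, or $A \otimes \mathbb{Q}$ has a finite-dimensional irreducible submodule $V$. In the second case $V$ contains a non-trivial element of $A$, hence an infinite orbit, and Lemma~\ref{lemma:finite.rank} applies. \end{proof}

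The \emph{FC-centre} of a group consists of its elements with finite conjugacy class. Dividing it out repeatedly, and taking unions at limit ordinals, produces an ascending series of normal subgroups of $G$. Its last term is the \emph{FC-hypercentre} $\mathrm{Z}(G)$. All non-trivial conjugacy classes of $G/\mathrm{Z}(G)$ are infinite.

\begin{thm}\label{theorem:boundary} Every finitely generated group $G$ carries a symmetric, fully supported measure $\mu \in \Ph(G)$ with the following properties.
\begin{enumerate}
\item[$(1)$] Every spread element of $G$ acts non-trivially on the Poisson boundary of $\mu$.
\item[$(2)$] If $G$ is amenable, then $N \cap K_{\mu} \subseteq \mathrm{Z}(G)$ for every soluble normal subgroup $N$ of $G$.
\end{enumerate} \end{thm}

\begin{proof} Let $\pi \colon G \to Q \defeq G/\mathrm{Z}(G)$ be the quotient map, and generate $Q$ by $\pi(S)$. For each element of $G$ having a separating measure in $\Ph(G)$, select one such measure. Do the same in $Q$, and lift the selected measures to $G$ along a section of $\pi$ that preserves word length. This yields a countable subset of $\Ph(G)$, and we choose $\mu$ for it by Lemma~\ref{lemma:mixture}. Assertion~(1) follows from Propositions~\ref{proposition:criterion} and~\ref{proposition:spread}.

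Now let $G$ be amenable. The measure $\pi_{\ast}\mu$ is fully supported, has finite entropy, and dominates the measures selected on $Q$. By Proposition~\ref{proposition:criterion} and Corollary~\ref{corollary:abelian}, the kernel $K_{\pi_{\ast}\mu}$ contains no non-trivial abelian normal subgroup of $Q$. Hence it contains no non-trivial soluble one. Harmonic functions pull back along $\pi$, so $\pi(K_{\mu}) \subseteq K_{\pi_{\ast}\mu}$. For a soluble normal subgroup $N$ of $G$, the group $\pi(N \cap K_{\mu})$ is therefore trivial. \end{proof}

The inclusion in~(2) is best possible, because $\mathrm{Z}(G) \subseteq K_{\mu}$ for every fully supported $\mu$; see~\cite{LZ,jaworski,EK}.

\section{The Liouville property for group extensions}\label{section:liouville}

On a non-amenable group, every fully supported measure has non-trivial Poisson boundary~\cite{furstenberg}. Together with Theorem~\ref{theorem:boundary}, this gives the following.

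\begin{cor}\label{corollary:liouville} Suppose that the finitely generated group $G$ satisfies one of the following conditions.
\begin{enumerate}
\item[$(1)$] Some soluble normal subgroup of $G$ is not contained in $\mathrm{Z}(G)$.
\item[$(2)$] There are a $\K G$-module $M$ and $a \in G$ such that $(a-1)M$ is finite-dimensional and generates an infinite-dimensional submodule.
\end{enumerate}
Then some symmetric, fully supported $\mu \in \Ph(G)$ has non-trivial Poisson boundary. \end{cor}

\begin{proof} Case~(1) is immediate. In case~(2), the elements $x \in G$ for which $(x-1)M$ is finite-dimensional form a normal subgroup. The map $x \mapsto (x-1)M$ is a linear support on it, so $a$ is spread. \end{proof}

Let us return to groups of exponential growth. For a quotient $Q$ of $G$, let $B_{n}(Q)$ be the image of $S^{n}$, and let
\[
v(Q) \, \defeq \, \lim\nolimits_{n \to \infty} \tfrac1n \log \vert B_{n}(Q) \vert \, = \, \inf\nolimits_{n \geq 1} \tfrac1n \log \vert B_{n}(Q) \vert .
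\]
For the growth of FC-central extensions, compare also~\cite{zheng}.

\begin{lem}\label{lemma:growth} We have $v(G/\mathrm{Z}(G)) = v(G)$. \end{lem}

\begin{proof} Let $N$ be the FC-centre of $G$ and let $\ell \geq 1$. Choose $T \subseteq S^{\ell}$ mapping bijectively onto $B_{\ell}(G/N)$. There is a finite conjugation-invariant set $\Sigma \subseteq N$ with $S^{\ell} \subseteq \Sigma T$, and then $S^{n\ell} \subseteq \Sigma^{n}T^{n}$ for all $n$. The centre of $\langle \Sigma \rangle$ has finite index in it, so $\vert \Sigma^{n} \vert$ grows polynomially. Hence $\ell\, v(G) \leq \log \vert B_{\ell}(G/N) \vert$ for all $\ell$, and $v(G/N) = v(G)$.

This handles the successor steps in the series defining $\mathrm{Z}(G)$. At a limit ordinal, each ball of the quotient has the same size as at some earlier stage. The lemma follows by transfinite induction. \end{proof}

\begin{cor}\label{corollary:growth} Let $G$ be a finitely generated group with a soluble normal subgroup $N$ such that $v(G/N) < v(G)$. Then $G$ carries a symmetric, fully supported probability measure with finite entropy, finite moments of all orders below $\frac12$, and non-trivial Poisson boundary. In particular, this holds if $G$ has exponential growth and $G/N$ has subexponential growth. \end{cor}

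\begin{proof} By Lemma~\ref{lemma:growth}, $N$ is not contained in $\mathrm{Z}(G)$. Apply Corollary~\ref{corollary:liouville}(1). \end{proof}

\begin{remark} We do not claim that the exponent $\frac12$ is optimal. In Theorem~\ref{theorem:boundary} it cannot be replaced by $1$. Indeed, a permutational wreath product of $\mathbb{Z}/2\mathbb{Z}$ with the first Grigorchuk group has growth $\exp(n^{\alpha_{0}})$, where $\alpha_{0} \approx 0.7674$~\cite{BE12}, and its base subgroup is abelian and not contained in the FC-hypercentre. On this group, every measure with a finite moment of order $\alpha_{0}$ has zero asymptotic entropy (see~\cite{erschler04,EZ}). \end{remark}

Our method depends on a linear support, or on an absolute value, and so says nothing about groups such as the simple ones. Corollary~\ref{corollary:growth} reduces the power moment question to the following case, which we leave open.

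\begin{problem} Let $G$ be a finitely generated amenable group of exponential growth whose growth rate does not drop modulo any soluble normal subgroup. Does $G$ carry a symmetric measure with finite entropy, a finite moment of some positive order, and non-trivial Poisson boundary? \end{problem}

\begin{thebibliography}{99}

\bibitem{bartholdi} L.~Bartholdi, \emph{On amenability of group algebras, I}, Israel J. Math. \textbf{168} (2008), 153--165.

\bibitem{BE12} L.~Bartholdi and A.~Erschler, \emph{Growth of permutational extensions}, Invent. Math. \textbf{189} (2012), 431--455.

\bibitem{BE17} L.~Bartholdi and A.~Erschler, \emph{Poisson--Furstenberg boundary and growth of groups}, Probab. Theory Related Fields \textbf{168} (2017), 347--372.

\bibitem{ChungFuchs} K.~L.~Chung and W.~H.~J.~Fuchs, \emph{On the distribution of values of sums of random variables}, Mem. Amer. Math. Soc. \textbf{6} (1951).

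\bibitem{cornut} C.~Cornut, \emph{On Harder--Narasimhan filtrations and their compatibility with tensor products}, Confluentes Math. \textbf{10} (2018).

\bibitem{derriennic} Y.~Derriennic, \emph{Quelques applications du th\'eor\`eme ergodique sous-additif}, Ast\'erisque \textbf{74} (1980), 183--201.

\bibitem{erschler04} A.~Erschler, \emph{Boundary behavior for groups of subexponential growth}, Ann. of Math. (2) \textbf{160} (2004), 1183--1210.

\bibitem{erschler05} A.~Erschler, \emph{Critical constants for recurrence of random walks on $G$-spaces}, Ann. Inst. Fourier (Grenoble) \textbf{55} (2005), 493--509.

\bibitem{EF} A.~Erschler and J.~Frisch, \emph{Poisson boundary of group extensions}, arXiv:2206.11111.

\bibitem{EK} A.~Erschler and V.~A.~Kaimanovich, \emph{Arboreal structures on groups and the associated boundaries}, Geom. Funct. Anal. \textbf{33} (2023), 694--748.

\bibitem{EZ} A.~Erschler and T.~Zheng, \emph{Growth of periodic Grigorchuk groups}, Invent. Math. \textbf{219} (2020), 1069--1155.

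\bibitem{FHTV} J.~Frisch, Y.~Hartman, O.~Tamuz and P.~Vahidi Ferdowsi, \emph{Choquet--Deny groups and the infinite conjugacy class property}, Ann. of Math. (2) \textbf{190} (2019), 307--320.

\bibitem{furstenberg} H.~Furstenberg, \emph{Boundary theory and stochastic processes on homogeneous spaces}, Proc. Sympos. Pure Math. \textbf{26} (1973), 193--229.

\bibitem{HN} G.~Harder and M.~S.~Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. \textbf{212} (1975), 215--248.

\bibitem{jaworski} W.~Jaworski, \emph{Countable amenable identity excluding groups}, Canad. Math. Bull. \textbf{47} (2004), 215--228.

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem{LZ} V.~Lin and M.~Zaidenberg, \emph{Liouville and Carath\'eodory coverings in Riemannian and complex geometry}, Amer. Math. Soc. Transl. Ser.~2 \textbf{184} (1998), 111--130.

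\bibitem{neumann} P.~M.~Neumann, \emph{The structure of finitary permutation groups}, Arch. Math. (Basel) \textbf{27} (1976), 3--17.

\bibitem{rosenblatt} J.~Rosenblatt, \emph{Ergodic and mixing random walks on locally compact groups}, Math. Ann. \textbf{257} (1981), 31--42.

\bibitem{sturm} K.-T.~Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. \textbf{338} (2003), 357--390.

\bibitem{tits} J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.

\bibitem{zheng} T.~Zheng, \emph{On FC-central extensions of groups of intermediate growth}, arXiv:2001.07814.

\end{thebibliography}

\end{document}
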